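\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hh}{\widehat{h}}

\begin{document}

\title[Irrationality of canonical heights]
{Irrationality of canonical heights in families of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical height of a rational point of infinite order on an elliptic curve is expected to be transcendental. We prove that it is irrational for almost every member of any non-isotrivial family over $\Q(T)$. If $P$ is a section of infinite order, then
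\[
\hh(P(t))\notin\Q
\]
for all but $(\log N)^{O(1)}$ integers $|t|\le N$, and for all but $N(\log N)^{O(1)}$ rationals $t$ of height at most $N$. More generally, given independent sections $P_1,\ldots,P_r$ and an integer $D$, the real period and the height pairings $\langle P_i(t),P_j(t)\rangle$, $i\le j$, satisfy no polynomial relation of degree at most $D$ over $\Q$, outside a set of the same size. In particular, the regulator of these points is almost always irrational.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a rational point $P$ on an elliptic curve over $\Q$, let
\[
\hh(P)=\frac12\lim_{n\to\infty}4^{-n}\log H(x(2^nP))
\]
be its canonical (N\'eron--Tate) height. It is conjectured that $\hh(P)$ is transcendental unless $P$ is a torsion point. This is a case of a problem of Silverman on the values of canonical heights, for which see Nguyen \cite{Nguyen}. We know of no point whose height has been shown in the literature to be irrational.

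We establish irrationality for almost all points in a family. Throughout, $E$ is an elliptic curve over $\Q(T)$ with non-constant $j$-invariant, given by a Weierstrass equation. We write $E_t$ and $P(t)$ for the specialisations of $E$ and of $P\in E(\Q(T))$ at $T=t$. The finitely many $t$ for which $E_t$ is not an elliptic curve are always counted as exceptions.

\begin{thm}
\label{thm:irr}
Let $P\in E(\Q(T))$ have infinite order. There is a constant $C$ such that, for every $N\ge3$, the number $\hh(P(t))$ is irrational for all but at most $(\log N)^C$ integers $|t|\le N$, and for all but at most $N(\log N)^C$ rationals $t$ of height at most $N$.
\end{thm}

The number of rationals of height at most $N$ has order $N^2$. As an example, the point $(0,1)$ on the curve $y^2=x^3+nx+1$ has irrational canonical height for all but $(\log N)^{O(1)}$ of the integers $1\le n\le N$.

Theorem \ref{thm:irr} is contained in the case $r=D=1$ of the next result. Here $\langle\,,\rangle$ is the height pairing, and $\omega(t)$ is the least positive real period of the invariant differential of $E_t$.

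\begin{thm}
\label{thm:main}
Let $P_1,\ldots,P_r\in E(\Q(T))$ be linearly independent over $\Z$, and let $D\ge1$. There is a constant $C$ with the following property. For all integers $N\ge3$ and $1\le b\le N$, there are at most $(\log N)^C$ reduced fractions $t=a/b$ with $|a|\le N$ for which the numbers
\[
\omega(t),\qquad \langle P_i(t),P_j(t)\rangle\quad(1\le i\le j\le r)
\]
satisfy a non-trivial polynomial relation over $\Q$ of degree at most $D$.
\end{thm}

The relation may depend on $t$, and no bound is imposed on its coefficients. Taking $D=r+1$, we obtain the following for every non-exceptional $t$.
\begin{itemize}
\item The determinant $\det(\langle P_i(t),P_j(t)\rangle)$ is irrational, and so is its product with $\omega(t)$. Hence the regulator of $E_t$ is irrational if $E_t(\Q)$ has rank $r$.
\item Two points in the group generated by the $P_i(t)$ have the same canonical height only if they agree up to sign.
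\item If $r=1$ and $E_t$ has analytic rank one, then $L'(E_t,1)$ and $L'(E_t,1)/\omega(t)$ are irrational. Indeed, by Gross--Zagier \cite{GZ} and Kolyvagin \cite{Kol}, $L'(E_t,1)$ is then a non-zero rational multiple of $\omega(t)\hh(P_1(t))$.
\end{itemize}
We do not prove transcendence, since the exceptional set grows with $D$. Nor does the argument decide whether an individual $t$ is exceptional.

Along the real line, $\hh(P(t))$ can be expressed through solutions of a differential system of the kind satisfied by $G$-functions. The theorems of Galochkin \cite{Gal}, Bombieri \cite{Bom}, the Chudnovskys \cite{CC} and Andr\'e \cite{AndreG} exclude relations of bounded degree between values of $G$-functions; see \cite[Section 3.3]{BBU} for a recent account. These theorems concern power series with algebraic coefficients, at points very close to the centre of the expansion. Our solutions involve constants such as $\log b$, and our points are arbitrary. We therefore prove a counting statement that is uniform over complex solutions. Galochkin's condition is recalled in Section \ref{sec:notation}.

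\begin{prop}
\label{prop:count}
Let $A$ be an $m\times m$ matrix over $\Q(T)$ that satisfies Galochkin's condition, and let $I\subseteq\R$ be an open interval containing no pole of $A$. Let $\xi:I\to\C^m$ be a solution of $\xi'=A\xi$ whose components are linearly independent over the algebraic closure of $\C(T)$. For $N\ge3$, the number of rationals $t\in I$ of height at most $N$ for which $\xi_1(t),\ldots,\xi_m(t)$ are linearly dependent over $\Q$ is
\[
O\left((\log N)^{m+1}\right),
\]
where the implied constant depends only on $A$.
\end{prop}

The example $\xi=(\log2,\log T)$, $t=2^k$, shows that some power of $\log N$ is needed. The proof uses high multiplicities at many points at once, as in the Schneider--Lang method (compare \cite{Herblot}), and an interpolation determinant in the manner of Laurent \cite{Laurent} and Bombieri--Pila \cite{BP}. The zero estimate is a form of Shidlovsky's lemma at several points (compare \cite{BB}). The use of symmetric powers goes back to Siegel, and our use of them for the dual system is akin to Chudnovsky's graded Pad\'e approximation \cite{Chud}. The treatment of the finite places in Section \ref{sec:heights} follows Tate's work \cite{Tate} on the variation of the canonical height.

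\section{Notation}
\label{sec:notation}

\begin{itemize}
\item The height of a reduced fraction is $H(a/b)=\max(|a|,|b|)$.
\item We write $U\ll V$ or $U=O(V)$ when $|U|\le cV$ for a constant $c$. In Section \ref{sec:count} this constant depends only on $A$. In Section \ref{sec:heights} it depends only on $E$, the points $P_i$ and $D$.
\item In Section \ref{sec:count} a parameter $J$ tends to infinity after all other data have been fixed. The constant in $O_*(\cdot)$ may depend on these data, but not on $J$.
\item For a square matrix $A$ over $\Q(T)$, choose $q\in\Z[T]$ such that $qA$ has entries in $\Z[T]$ and the zeros of $q$ are the poles of $A$. Define matrices $A_k$ by requiring $y^{(k)}=A_ky$ for all solutions of $y'=Ay$. The system satisfies \emph{Galochkin's condition} if the coefficients of the polynomial matrices $q^kA_k/k!$, $k\le n$, have a common denominator that grows at most exponentially with $n$. This condition holds for Gauss--Manin systems. It is preserved by passing to duals, symmetric powers and extensions (that is, block triangular systems). See \cite[Chapters IV and V]{AndreG}.
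\item For $U=(u,v)$ and $U^*=(u^*,v^*)$ we put $[U,U^*]=uv^*-vu^*$. Vectors are treated as columns when multiplied by matrices.
\end{itemize}

\section{Proof of Proposition \ref{prop:count}}
\label{sec:count}

Let $\delta(t)$ be the distance from $t\in\R$ to the set consisting of $\sqrt{-1}$ and the poles of $A$. By Liouville's inequality, every rational $t\in I$ of height at most $N$ satisfies $N^{-O(1)}\le\delta(t)\ll N$. A dyadic decomposition covers these rationals by $O(\log N)$ intervals $[z_0-\rho,z_0+\rho]$ with
\begin{equation}
\label{eq:disc}
z_0\in I,\qquad \rho=\delta(z_0)/5,\qquad \rho^{-1}+\rho+|z_0|\le N^{O(1)}.
\end{equation}
Fix one of these intervals, and let $\cH$ be the set of points in it that are counted in the proposition. We may assume that $\cH$ is non-empty, and it is enough to show that
\begin{equation}
\label{eq:goal}
\#\cH\ll(\log N)^m.
\end{equation}

The solutions of $\xi'=A\xi$ and of the dual system $y'=-A^{\mathsf T}y$ are holomorphic near the closed disc $\cD=\{|z-z_0|\le4\rho\}$. Let $\cS$ be the $m$-dimensional space of solutions of the dual system. For $y\in\cS$, the scalar product $y\cdot\xi$ is constant. For each $h\in\cH$, choose a non-zero $c_h\in\Z^m$ with $c_h\cdot\xi(h)=0$, and let $y_h\in\cS$ be the solution with $y_h(h)=c_h$. Then $y_h$ has rational Taylor coefficients at $h$, and
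\begin{equation}
\label{eq:hyper}
y_h\cdot\xi=0\qquad(h\in\cH).
\end{equation}

Let $\ell\ge1$ be an integer, to be chosen later. Let $\cF$ be the $\Q(T)$-space of forms of degree $\ell$ in $m$ variables, so that $\dim\cF\le(\ell+1)^{m-1}$. For $F\in\cF$ and $y\in\cS$, we write $F(y)$ for the function $F(T,y(T))$. The dual system defines an operator $\partial$ on $\cF$ with $(\partial F)(y)=F(y)'$. For $\cK\subseteq\cH$, put
\begin{align*}
\cI(\cK)&=\{F\in\cF: F(y_h)=0\text{ identically for all }h\in\cK\},\\
d(\cK)&=\dim_{\Q(T)}\cF/\cI(\cK),\\
w(\cK)&=\dim_\C\operatorname{span}\{y_h^{\otimes\ell}:h\in\cK\}.
\end{align*}
The subspace $\cI(\cK)$ is stable under $\partial$. The first lemma is the only place where \eqref{eq:hyper} is used.

\begin{lem}
\label{lem:hilbert}
For every non-empty $\cK\subseteq\cH$ we have $d(\cK)\ge\ell\,w(\cK)/m$.
\end{lem}

\begin{proof}
Let $K$ be the Picard--Vessiot field of the system over $\C(T)$, and let $G$ be the identity component of its differential Galois group. The fixed field of $G$ is algebraic over $\C(T)$; see \cite[Chapter 1]{vdPS}. Put
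\[
Y=\{y_h:h\in\cK\},\qquad X=\bigcup_{h\in\cK}Gy_h\subseteq\cS.
\]
Let $\varphi_X(j)$ be the dimension of the space of restrictions to $X$ of the forms of degree $j$ on $\cS$, and define $\varphi_Y(j)$ in the same way. Then $\varphi_Y(\ell)=w(\cK)$.

Every $F\in\cI(\cK)$ satisfies $F(y)=0$ for all $y\in X$. Choose a point of $\cD$ at which a basis of $\cI(\cK)$ specialises to linearly independent forms, and identify $\cS$ with $\C^m$ by evaluation at this point. We see that
\begin{equation}
\label{eq:phiX}
\varphi_X(\ell)\le d(\cK).
\end{equation}

Consider the space of vectors in $K^m$ that are orthogonal to $\gamma\xi$ for all $\gamma\in G$. It is stable under $G$, so its reduced echelon basis is fixed by $G$ and has algebraic entries. By the hypothesis on $\xi$, this space is zero. Since $(\gamma y_h)\cdot\xi=y_h\cdot\gamma^{-1}\xi$, it follows that the linear form $y\mapsto y\cdot\xi$ does not vanish identically on any orbit $Gy_h$. The orbits are irreducible, so multiplication by this linear form is injective on restrictions of forms to $X$. By \eqref{eq:hyper}, all the products vanish on $Y$. Thus $\varphi_X(j)\ge\varphi_X(j-1)+\varphi_Y(j)$, and therefore
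\begin{equation}
\label{eq:sum}
\varphi_X(\ell)\ge\sum_{j=0}^{\ell}\varphi_Y(j).
\end{equation}

Fix a monomial order. Then $\varphi_Y(j)$ is the number of monomials of degree $j$ outside the initial ideal of the homogeneous ideal of $Y$. The set $\mathcal E$ of exponent vectors of the monomials outside this initial ideal is closed under decreasing a coordinate. Hence
\[
(j+1)\varphi_Y(j+1)=\sum_{\substack{e\in\mathcal E\\|e|=j+1}}\sum_{i=1}^me_i
\le\sum_{\substack{e\in\mathcal E\\|e|=j}}\sum_{i=1}^m(e_i+1)=(j+m)\varphi_Y(j).
\]
Summing over $0\le j<\ell$ gives $\ell\varphi_Y(\ell)\le m\sum_{j<\ell}\varphi_Y(j)$. The lemma now follows from \eqref{eq:phiX} and \eqref{eq:sum}.
\end{proof}

From now on, $\cK$ is a non-empty subset of $\cH$ for which $\#\cK/d(\cK)$ is maximal. We write $d=d(\cK)$ and $w=w(\cK)$. By maximality,
\begin{equation}
\label{eq:max}
\#\cH\le(\ell+1)^{m-1}\,\frac{\#\cK}{d}.
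\end{equation}
Choose monomials $M_1,\ldots,M_d$ that form a basis of $V=\cF/\cI(\cK)$.

\begin{lem}
\label{lem:zero}
Let $F=\sum_{j=1}^dp_jM_j$, where $p_1,\ldots,p_d\in\Q[T]$ have degree less than $J$ and are not all zero. Then
\[
\min_{h\in\cK}\ord_hF(y_h)\le\frac{dJ}{\#\cK}+O_*(1),
\]
uniformly in $F$.
\end{lem}

\begin{proof}
Let $V_0\subseteq V$ be the $\Q(T)$-span of $F,\partial F,\partial^2F,\ldots$, and let $s\ge1$ be its dimension. Then $F,\ldots,\partial^{s-1}F$ is a basis of $V_0$. Let $\cK_0$ be the set of $h\in\cK$ for which $F(y_h)$ vanishes identically, and put $\cK_1=\cK\setminus\cK_0$. We have $V_0\subseteq\cI(\cK_0)/\cI(\cK)$, so $d(\cK_0)\le d-s$. The choice of $\cK$ now gives $\#\cK_0\le(d-s)\#\cK/d$, that is,
\begin{equation}
\label{eq:K1}
\#\cK_1\ge s\,\#\cK/d.
\end{equation}

Let $W$ be a non-zero $s\times s$ minor of the matrix of coordinates of $F,\ldots,\partial^{s-1}F$ in the basis $M_j$. Let $q_1$ be a common denominator of the coordinates of the $\partial M_j$. Then $q_1^{s(s-1)/2}W$ is a polynomial of degree at most $sJ+O_*(1)$.

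Fix $h\in\cK_1$, and put $n_h=\ord_hF(y_h)$. Let $\mathcal O$ be the local ring of $\Q(T)$ at $h$, and let $\Lambda\subseteq V$ be the image of the forms with coefficients in $\mathcal O$. Since $A$ is regular at $h$, the module $\Lambda\cap V_0$ is stable under $\partial$. It is free of rank $s$, say with basis $F_1,\ldots,F_s$, and it contains $F$. The vector $(F_i(y_h))_{i\le s}$ is thus a non-zero solution of a linear differential system that is regular at $h$. In particular, it does not vanish at $h$.

Write $\partial^kF=\sum_i\beta_{ki}F_i$ for $0\le k<s$, where $\beta_{ki}\in\mathcal O$. Each function $(\partial^kF)(y_h)$ has order at least $n_h-s$ at $h$. Multiplying by the adjugate matrix, we find that
\[
\ord_h\det(\beta_{ki})\ge n_h-s.
\]
The module $\Lambda$ is finitely generated and does not depend on $F$. So the coordinates of the $F_i$ in the basis $M_j$ have poles of order $O_*(1)$ at $h$, and hence $\ord_hW\ge n_h-O_*(1)$. Counting the zeros of $q_1^{s(s-1)/2}W$ gives
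\[
\sum_{h\in\cK_1}n_h\le sJ+O_*(1).
\]
Together with \eqref{eq:K1}, this proves the lemma.
\end{proof}

By Lemma \ref{lem:zero}, there is a positive integer
\begin{equation}
\label{eq:n}
n=\frac{dJ}{\#\cK}+O_*(1)
\end{equation}
for which the following rational matrix has linearly independent columns. Its rows are indexed by the pairs $(h,k)$ with $h\in\cK$ and $0\le k\le n$. Its columns are indexed by the pairs $(e,j)$ with $0\le e<J$ and $1\le j\le d$. The corresponding entry is the coefficient of $(T-h)^k$ in the Taylor series of $T^eM_j(y_h)$. Let $\Theta$ be a non-zero minor of this matrix of order $R=dJ$.

\begin{lem}
\label{lem:lower}
We have $\log|\Theta|\ge-O(R(J+\ell n)\log N)$.
\end{lem}

\begin{proof}
We apply Galochkin's condition to the dual system, whose matrices we denote by $A_k^*$. Let $D_n=e^{O(n)}$ be a common denominator for $q^kA_k^*/k!$, $k\le n$. Let $g$ be the largest degree of $q$ and of the entries of $qA$. By induction, the entries of $q^kA_k^*$ have degree at most $gk$.

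If $h$ has denominator $b$, then the Taylor coefficients $A_k^*(h)c_h/k!$ of $y_h$ with $k\le n$ have the common denominator
\[
D_n\,|b^gq(h)|^n\le N^{O(n)}.
\]
Each row of $\Theta$ therefore has a common denominator at most $N^{J+O(\ell n)}$. Since $\Theta\ne0$, the lemma follows.
\end{proof}

\begin{lem}
\label{lem:upper}
For $J\ge2$ we have
\[
\log|\Theta|\le-\frac{\log2}{4}\cdot\frac{R^2}{w}+O(R(J+n)\log N)+O_*(J\log J).
\]
\end{lem}

\begin{proof}
Choose $h_1,\ldots,h_w\in\cK$ such that the $y_{h_i}^{\otimes\ell}$ are linearly independent. There are constants $\theta_{h,i}$, independent of $j$, with
\[
M_j(y_h)=\sum_{i=1}^w\theta_{h,i}M_j(y_{h_i})\qquad(h\in\cK).
\]
Put $\tau=(T-z_0)/(4\rho)$ and expand
\[
T^eM_j(y_{h_i})=\sum_{\nu\ge0}f_{(i,\nu),(e,j)}\,\tau^\nu.
\]
By \eqref{eq:disc} and Cauchy's inequality on $\cD$, these coefficients are $O_*(N^{O(J)})$. Let $g_{(h,k),(i,\nu)}$ be the coefficient of $(T-h)^k$ in $\theta_{h,i}\tau^\nu$. On the circle $|T-h|=\rho$ we have $|\tau|\le1/2$, so
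\[
|g_{(h,k),(i,\nu)}|\le|\theta_{h,i}|\,\rho^{-k}2^{-\nu}=O_*\left(N^{O(n)}2^{-\nu}\right).
\]

Our matrix is the product of the matrices $g$ and $f$. The Cauchy--Binet formula gives
\[
|\Theta|\le(R!)^2e^{O_*(R)}N^{O(R(J+n))}\sum2^{-(\nu_1+\cdots+\nu_R)},
\]
where the sum is over all sets of $R$ distinct pairs $(i_1,\nu_1),\ldots,(i_R,\nu_R)$. A given value of $\nu$ occurs in at most $w$ of these pairs, whence
\[
\nu_1+\cdots+\nu_R\ge\sum_{k=0}^{R-1}\left\lfloor\frac kw\right\rfloor\ge\frac{R^2}{2w}-R.
\]
The sum is therefore at most
\[
2^{-R^2/(4w)+R/2}\Bigl(w\sum_{\nu\ge0}2^{-\nu/2}\Bigr)^R,
\]
and the lemma follows.
\end{proof}

We now compare Lemmas \ref{lem:lower} and \ref{lem:upper}, divide by $RJ$, and let $J\to\infty$. The terms $O_*(\cdot)$, which carry all the dependence on the sizes of $\xi$ and of the $c_h$, disappear. By \eqref{eq:n} we obtain
\[
\frac dw\ll\left(1+\frac{\ell d}{\#\cK}\right)\log N.
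\]
By Lemma \ref{lem:hilbert}, there is thus a constant $C_1$, depending only on $A$, such that
\[
\ell\le C_1\left(1+\frac{\ell d}{\#\cK}\right)\log N.
\]
We choose $\ell=\lceil2C_1\log N\rceil$. Then $\#\cK/d\le2C_1\log N$, and \eqref{eq:max} yields \eqref{eq:goal}. This proves Proposition \ref{prop:count}.

\section{Proof of Theorems \ref{thm:irr} and \ref{thm:main}}
\label{sec:heights}

A change of Weierstrass equation multiplies $\omega(t)$ by a non-zero rational number, for all but finitely many $t$. Replacing the $P_i$ by non-zero multiples does the same to the height pairings. Neither operation affects Theorem \ref{thm:main}, so we may make the following choices.
\begin{itemize}
\item The curve $E$ is given by $y^2=4x^3-g_2x-g_3$, where $g_2,g_3\in4\Z[T]$, and this equation is minimal at every prime of $\Q[T]$. We put $\Delta=g_2^3-27g_3^2$. We also fix a second equation with the same properties in the variable $1/T$.
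\item For both equations, each $P_i$ reduces to a non-singular point at every prime of the polynomial ring. This can be arranged because the component groups of the fibres are finite. Moreover, $P_i\in2E(\Q(T))$.
\end{itemize}
Let $\cQ$ consist of the points $P_i$ and the points $P_i+P_j$ with $i<j$. The numbers $\hh(Q(t))$, $Q\in\cQ$, are obtained from the height pairings by an invertible linear substitution over $\Q$, so we may work with them instead. For $Q\in\cQ$ we write
\[
Q=(x_Q,y_Q)=(X_Q/Z_Q^2,\;Y_Q/Z_Q^3),
\]
where $X_Q,Y_Q,Z_Q\in\Q[T]$ and $X_Q$ is coprime to $Z_Q$.

Remove from $\R$ the zeros of $\Delta\prod_QZ_Q$ and the poles of the finitely many rational functions that occur in \eqref{eq:add} and Lemma \ref{lem:ode} below. These functions depend only on $E$ and the $P_i$. Finitely many open intervals remain, and it suffices to treat one of them, say $I$.

Let $\sigma,\zeta,\wp$ be the Weierstrass functions with invariants $g_2(t),g_3(t)$. Let $\eta(t)$ be the quasi-period defined by $\zeta(z+\omega)=\zeta(z)+\eta$. For $t\in I$, the point $P_i(t)$ lies on the identity component of $E_t(\R)$. So there is a real analytic function $u_i:I\to\R$ with $P_i(t)=(\wp(u_i),\wp_z(u_i))$. For $Q=\sum_in_iP_i\in\cQ$, put
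\begin{gather*}
u_Q=\sum_in_iu_i,\qquad v_Q=\zeta(u_Q),\qquad U_Q=(u_Q,v_Q),\\
L_Q=\tfrac12u_Qv_Q-\log|\sigma(u_Q)|+\log|Z_Q|.
\end{gather*}
We abbreviate $U_{P_i}$ to $U_i=(u_i,v_i)$, and put $\Omega=(\omega,\eta)$. All these functions are analytic on $I$. By the addition formula for $\zeta$,
\begin{equation}
\label{eq:add}
v_Q-\sum_in_iv_i\in\Q(T).
\end{equation}

\begin{lem}
\label{lem:height}
Let $N\ge3$ and $1\le b\le N$. There is a set of at most $(\log N)^{O(1)}$ vectors $\kappa\in\R^{\cQ}$ such that, for every reduced fraction $t=a/b\in I$ with $|a|\le N$, one of these vectors satisfies
\begin{equation}
\label{eq:height}
\hh(Q(t))=L_Q+\kappa_Q+\frac{u_Q(\eta u_Q-\omega v_Q)}{2\omega}\qquad(Q\in\cQ),
\end{equation}
where the right-hand side is evaluated at $t$.
\end{lem}

\begin{proof}
We have $\hh=\lambda_\infty+\sum_p\lambda_p$, where the local heights are normalised as in \cite[Chapter VI]{Sil} and do not depend on the equation. Since $u_Q$ and $\omega$ are real, \cite[Theorem VI.3.2]{Sil} gives
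\[
\lambda_\infty(Q(t))=\frac{\eta u_Q^2}{2\omega}-\log|\sigma(u_Q)|-\frac1{12}\log|\Delta(t)|.
\]
By the product formula, \eqref{eq:height} holds with $\kappa_Q=\sum_p\kappa_{Q,p}$, where
\[
\kappa_{Q,p}=\lambda_p(Q(t))+\log|Z_Q(t)|_p+\tfrac1{12}\log|\Delta(t)|_p.
\]
It remains to count the possible values of this sum. For a point with non-singular reduction on a $p$-integral equation, \cite[Theorem VI.4.1]{Sil} states that
\begin{equation}
\label{eq:local}
\lambda_p=\tfrac12\log\max(1,|x|_p)-\tfrac1{12}\log|\Delta|_p.
\end{equation}

The polynomials $X_Q,Z_Q$ are coprime. So are $Y_Q$ and $12X_Q^2-g_2Z_Q^4$, because $Q$ meets no singular point of a fibre. Fix B\'ezout identities for both pairs, and do the same for the second equation. Let $S$ be a finite set of primes, containing $2$ and $3$, such that the non-zero coefficients of all these polynomials and identities, and of the two discriminants, are units outside $S$.

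If $p\notin S$ and $p\nmid b$, the B\'ezout identities show that $Q(t)$ has non-singular reduction and that $\max(1,|x_Q(t)|_p)=|Z_Q(t)|_p^{-2}$. By \eqref{eq:local} we have $\kappa_{Q,p}=0$.

If $p\notin S$ and $p\mid b$, the same argument applies to the second equation at $1/t$. Here $|t|_p=|b|_p^{-1}>1$, so the $p$-adic absolute value of each polynomial involved is that of a single monomial. Hence $\kappa_{Q,p}$ is a fixed rational multiple of $\log|b|_p$, and it does not depend on $a$.

Finally, let $p\in S$. Take a $p$-minimal equation for $E_t$, with coordinate $x_{\min}$, and let $\nu\ll\log N$ be the valuation of its discriminant. The explicit formulae of \cite[Theorem 5.2]{Sil88} show that
\[
\lambda_p(Q(t))=\tfrac12\log\max(1,|x_{\min}(Q(t))|_p)+\varepsilon\log p,
\]
where $|\varepsilon|\le\nu$ and $24\nu\varepsilon\in\Z$. The numbers $\log\max(1,|x_{\min}(Q(t))|_p)$, $\log|Z_Q(t)|_p$ and $\log|\Delta(t)|_p$ are integer multiples of $\log p$ of size $O(\log N)$. So $\kappa_{Q,p}$ takes at most $(\log N)^{O(1)}$ values. Since $S$ and $\cQ$ are fixed, the lemma follows.
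\end{proof}

\begin{lem}
\label{lem:ode}
There are a $2\times2$ matrix $B$ over $\Q(T)$ of trace zero, vectors $f_Q\in\Q(T)^2$ and functions $e_Q\in\Q(T)$ such that
\[
\Omega'=B\Omega,\qquad U_Q'=BU_Q+f_Q,\qquad L_Q'=\tfrac12[U_Q,f_Q]+e_Q.
\]
The first equation also holds for every other period and its quasi-period.
\end{lem}

\begin{proof}
We use Weierstrass's equations \cite{Wei}
\begin{align*}
4g_2\sigma_{g_2}+6g_3\sigma_{g_3}&=z\sigma_z-\sigma,\\
12g_3\sigma_{g_2}+\tfrac23g_2^2\sigma_{g_3}&=\sigma_{zz}+\tfrac1{12}g_2z^2\sigma.
\end{align*}
Since $\Delta\ne0$, there are $\alpha,\beta\in\Q(T)$ with
\[
(g_2',g_3')=\alpha\,(4g_2,6g_3)+\beta\,(12g_3,\tfrac23g_2^2).
\]
This gives the first of the following formulae for the derivatives at fixed $z$. The other two follow by differentiating with respect to $z$:
\begin{align*}
\partial_T\log\sigma&=\alpha(z\zeta-1)+\beta\left(\zeta^2-\wp+\tfrac1{12}g_2z^2\right),\\
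\partial_T\zeta&=\alpha(\zeta-z\wp)+\beta\left(-2\zeta\wp-\wp_z+\tfrac16g_2z\right),\\
\partial_T\wp&=\alpha(2\wp+z\wp_z)+\beta\left(4\wp^2+2\zeta\wp_z-\tfrac23g_2\right).
\end{align*}
We drop the subscript $Q$. Differentiating $x=\wp(u)$ and $v=\zeta(u)$, we obtain
\[
u'=-\alpha u-2\beta v+f_1,\qquad v'=\tfrac16\beta g_2u+\alpha v+f_2,
\]
where
\[
f_1=\frac{x'-2\alpha x-\beta(4x^2-\frac23g_2)}{y},\qquad f_2=-xf_1-\beta y.
\]
This defines $B$ and $f_Q=(f_1,f_2)$. The same equations hold when a period is added to $u$, and subtraction gives the equation for the periods. Finally,
\begin{align*}
(\log|\sigma(u)|)'&=-\beta v^2+\tfrac1{12}\beta g_2u^2+f_1v-\alpha-\beta x,\\
\left(\tfrac12uv\right)'&=-\beta v^2+\tfrac1{12}\beta g_2u^2+\tfrac12(f_1v+f_2u).
\end{align*}
The equation for $L_Q$ follows, with $e_Q=\alpha+\beta x+Z_Q'/Z_Q$.
\end{proof}

Let $\widetilde\Omega$ consist of a second period, independent of $\omega$, and its quasi-period. Then $\Omega,\widetilde\Omega$ is a basis of solutions of the Gauss--Manin system $Y'=BY$. Let $K_0$ be the field generated over $\C(T)$ by their four entries. We need the following theorem of Bertrand \cite[Th\'eor\`eme 5]{Ber} and Andr\'e \cite[Theorem 3]{AndreMT}. Its hypotheses are that $j(E)$ is non-constant and that the $P_i$ are linearly independent.

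\begin{lem}
\label{lem:andre}
The $2r$ functions $u_1,v_1,\ldots,u_r,v_r$ are algebraically independent over $K_0$.
\end{lem}

We extend it to include the functions $L_Q$.

\begin{lem}
\label{lem:indep}
The functions $\omega$, $\eta$, $u_i$, $v_i$ $(1\le i\le r)$ and $L_Q$ $(Q\in\cQ)$ are algebraically independent over $\C(T)$.
\end{lem}

\begin{proof}
Since $j(E)$ is non-constant, the monodromy group has finite index in $\mathrm{SL}_2(\Z)$. The orbit of $\Omega$ is thus Zariski dense in the plane of solutions of $Y'=BY$, and so $\omega,\eta$ are algebraically independent over $\C(T)$. By Lemma \ref{lem:andre}, it remains to show that the $L_Q$ are algebraically independent over the differential field
\[
K_1=K_0(u_1,v_1,\ldots,u_r,v_r).
\]

Suppose that they are not. By \eqref{eq:add} and Lemma \ref{lem:ode}, we have $L_Q'\in K_1$. Ostrowski's theorem \cite{Ost} on algebraically dependent primitives then gives complex constants $c_Q$, not all zero, with
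\[
\Phi=\sum_{Q\in\cQ}c_QL_Q\in K_1.
\]

Let $\mathbf a=(a_1,\ldots,a_r)$ be a tuple of solutions of $Y'=BY$. By Lemma \ref{lem:andre}, the substitution $U_i\mapsto U_i+a_i$ defines an automorphism $\gamma_{\mathbf a}$ of $K_1$ over $K_0$. By Lemma \ref{lem:ode}, it commutes with differentiation. It sends $U_Q$ to $U_Q+a_Q$, where $a_Q=\sum_in_ia_i$ for $Q=\sum_in_iP_i$. As $B$ has trace zero, we have $[a_Q,U_Q]'=[a_Q,f_Q]$. Comparing derivatives, we find that
\[
\gamma_{\mathbf a}\Phi-\Phi=\frac12\sum_Qc_Q[a_Q,U_Q]+\text{constant}.
\]
For a second tuple $\mathbf a^*$ it follows that
\[
(\gamma_{\mathbf a^*}-1)(\gamma_{\mathbf a}-1)\Phi=\frac12\sum_Qc_Q[a_Q,a_Q^*].
\]
The two automorphisms commute, so the left-hand side is symmetric in $\mathbf a$ and $\mathbf a^*$. The right-hand side is antisymmetric, and hence both vanish.

Now take $a_i=s_i\Omega$ and $a_i^*=s_i\widetilde\Omega$ with $s_i\in\C$. Since $[\Omega,\widetilde\Omega]\ne0$, we obtain
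\[
\sum_ic_{P_i}s_i^2+\sum_{i<j}c_{P_i+P_j}(s_i+s_j)^2=0
\]
for all $s_1,\ldots,s_r$. This forces every $c_Q$ to be zero, which is a contradiction.
\end{proof}

We can now prove Theorem \ref{thm:main}. For $\kappa\in\R^{\cQ}$, consider the vector
\[
\Xi_\kappa=\bigl(1,\ \omega,\ \eta,\ u_1,\ v_1,\ \ldots,\ u_r,\ v_r,\ (L_Q+\kappa_Q)_{Q\in\cQ}\bigr).
\]
By \eqref{eq:add} and Lemma \ref{lem:ode}, it satisfies a linear differential system over $\Q(T)$ that has no pole in $I$ and does not depend on $\kappa$. This system is block triangular, and each diagonal block is either zero or the Gauss--Manin matrix $B$. It therefore satisfies Galochkin's condition.

Let $\xi_\kappa$ be the vector of all monomials of degree $3D$ in the entries of $\Xi_\kappa$. It solves a symmetric power of this system, which again satisfies Galochkin's condition. By Lemma \ref{lem:indep}, the components of $\xi_\kappa$ are linearly independent over the algebraic closure of $\C(T)$. Proposition \ref{prop:count} shows that, uniformly in $\kappa$, there are at most $(\log N)^{O(1)}$ rationals $t\in I$ of height at most $N$ at which the components of $\xi_\kappa(t)$ are linearly dependent over $\Q$.

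Fix $b\le N$, and let $t=a/b\in I$ be a reduced fraction with $|a|\le N$. Suppose that
\[
F\bigl(\omega(t),(\hh(Q(t)))_{Q\in\cQ}\bigr)=0
\]
for a non-zero polynomial $F$ over $\Q$ of degree at most $D$. Let $\kappa$ be the vector attached to $t$ by Lemma \ref{lem:height}. We substitute \eqref{eq:height} into $F$, express $u_Q$ and $v_Q$ through the $u_i$ and $v_i$ by means of \eqref{eq:add}, and multiply by $\omega^D$. The result is a polynomial relation over $\Q$, of degree at most $3D$, between the entries of $\Xi_\kappa(t)$. The polynomial so obtained is non-zero, because setting the variables $u_i$ equal to zero turns it into
\[
\omega^DF\bigl(\omega,(L_Q+\kappa_Q)_{Q\in\cQ}\bigr).
\]
Thus the components of $\xi_\kappa(t)$ are linearly dependent over $\Q$.

For the given $b$ there are $O(1)$ intervals $I$, at most $(\log N)^{O(1)}$ vectors $\kappa$ for each interval, and at most $(\log N)^{O(1)}$ such points $t$ for each vector. This proves Theorem \ref{thm:main}. Theorem \ref{thm:irr} follows from the case $r=D=1$, on taking $b=1$ for the integers and summing over $b\le N$ for the rationals.

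\end{document}
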